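\documentclass[a4paper]{amsart}

\usepackage[T1]{fontenc}
\usepackage{lmodern,microtype,amsmath,amssymb,enumitem}
\usepackage[a4paper,textwidth=15cm,textheight=22cm]{geometry}
\usepackage{thmtools,thm-restate}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{fct}[thm]{Fact}
\theoremstyle{definition}
\newtheorem{definition}[thm]{Definition}
\theoremstyle{remark}
\newtheorem*{Rem}{Remark}
\setlist[enumerate]{label=(\roman*),itemsep=0.3ex}

\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gal}{Gal}
\newcommand{\acleq}{\operatorname{acl}^{\mathrm{eq}}}
\newcommand{\Meq}{M^{\mathrm{eq}}}
\newcommand{\Teq}{T^{\mathrm{eq}}}
\newcommand{\BN}{\mathbb N}
\newcommand{\BQ}{\mathbb Q}
\newcommand{\FC}{\mathfrak C}
\newcommand{\ind}{\mathrel{\ooalign{\hidewidth$\vert$\hidewidth\cr\raise-0.9ex\hbox{$\smile$}}}}

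\title{The Small Index Property for Simple Theories}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let $M$ be a countable structure whose theory is simple and which realises all strong types over its finite subsets. We show that every subgroup of $\Aut(M)$ of index less than $2^{\aleph_0}$ contains the pointwise stabiliser of the imaginary algebraic closure of a finite set, and we prove the corresponding automatic continuity statement. This covers all $\omega$-categorical simple structures and all countable saturated $\omega$-stable structures. In particular, every $G$-finite $\omega$-categorical simple structure has the small index property, which answers a question of Lascar for simple theories. The proof uses Ramsey canonisation, as Karl and Pinsker do for clones.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{Automorphism groups and the small index property}

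The automorphism group of a countable structure $M$ is a Polish group under pointwise convergence, and the pointwise stabilisers of finite sets form a neighbourhood base of the identity. Every open subgroup has countable index. One says that $M$ has the \emph{small index property} if, conversely, every subgroup of index less than $2^{\aleph_0}$ is open. In that case the topology can be read off from the abstract group. For $\omega$-categorical structures, the topological group in turn determines $M$ up to bi-interpretability~\cite{AZ}, so the small index property is one of the main routes to reconstructing a structure from its symmetries. We refer to~\cite{Macpherson,MarimonPinsker} for surveys.

\subsection{The role of Galois groups}

There is a well-known obstruction. For a finite set $A\subseteq M$, let $\acleq(A)$ be the set of imaginary elements which are algebraic over $A$, and let $\Gal(A)$ be the profinite group of its elementary permutations over $A$. Profinite groups may have non-open subgroups of finite index, and these pull back to $\Aut(M)$. This is how an $\omega$-categorical structure of Cherlin and Hrushovski, for which $\Gal(\emptyset)=(\mathbb Z/2\mathbb Z)^{\BN}$, fails the small index property; see~\cite{Lascar91,EvansHewitt}. An $\omega$-categorical structure is called \emph{$G$-finite} if all the groups $\Gal(A)$ are finite. The question whether such structures have the small index property goes back to Lascar~\cite{Lascar91}.\footnote{Lascar's original definition asks for finiteness of the Lascar groups over finite sets. It implies the condition used here, so our results apply under either definition.} It is the main case of the following problem.

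\begin{quote}
\emph{When does every subgroup of $\Aut(M)$ of index less than $2^{\aleph_0}$ contain the pointwise stabiliser $\Aut(M/\acleq(A))$ for some finite set $A$?}
\end{quote}

\subsection{Known answers}

The first positive results concerned individual structures: the pure set~\cite{DNT}, vector spaces~\cite{Evans86}, and the rational order and the atomless Boolean algebra~\cite{Truss}. Lascar obtained the above conclusion for countable saturated almost strongly minimal structures~\cite{Lascar92}. For uncountable saturated structures there is a general theorem of Lascar and Shelah~\cite{LascarShelah}, whose proof depends on uncountability.

The most widely used method is due to Hodges, Hodkinson, Lascar, and Shelah~\cite{HHLS}, who derived the small index property of $\omega$-stable $\omega$-categorical structures and of the random graph from the existence of \emph{ample generics}. Kechris and Rosendal showed that ample generics also yield automatic continuity~\cite{KR}. They are usually obtained from the extension property for partial automorphisms, as for free amalgamation classes~\cite{Herwig,SinioraSolecki}. This property can fail badly even for stable structures: the automorphism groups of Hrushovski's sparse $\omega$-categorical graphs are not amenable, and these graphs have no $\omega$-categorical Ramsey expansions either~\cite{EHN}. To our knowledge, the problem has remained open both for $\omega$-categorical stable structures and for countable saturated $\omega$-stable structures.

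\subsection{Our contribution}

We settle both cases, in the wider setting of simple theories. Call $M$ \emph{a-saturated} if, for every finite $A\subseteq M$, it realises every type of a finite tuple over $\acleq(A)$. Countable $\omega$-categorical structures and countable saturated $\omega$-stable structures are a-saturated, because their types over finite sets have finite multiplicity. A \emph{Bergman sequence} in a group is an increasing sequence $(W_j)_{j\in\BN}$ of symmetric subsets which cover the group and satisfy $W_j^2\subseteq W_{j+1}$. The group has \emph{uncountable strong cofinality} if it is a member of each of its Bergman sequences.

\begin{restatable}{thm}{MainThm}\label{thm:main}
Let $M$ be a countable a-saturated structure whose theory is simple.
\begin{enumerate}
\item Every subgroup of $\Aut(M)$ of index less than $2^{\aleph_0}$ contains $\Aut(M/\acleq(A))$ for some finite $A\subseteq M$.
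\item If $\pi$ is a homomorphism from $\Aut(M)$ to a separable topological group and $V$ is a neighbourhood of the identity in that group, then $\pi$ maps $\Aut(M/\acleq(A))$ into $V$ for some finite $A\subseteq M$.
\item Every Bergman sequence in $\Aut(M)$ has a member containing $\Aut(M/\acleq(A))$ for some finite $A\subseteq M$.
\end{enumerate}
\end{restatable}

For these structures, then, the Galois groups are the only source of discontinuity. The theorem applies, for instance, to Hrushovski's stable and supersimple $\omega$-categorical constructions and to the countable saturated differentially closed field of characteristic zero. It also gives a positive answer to Lascar's question for simple theories.

\begin{restatable}{cor}{MainCor}\label{cor:main}
Let $M$ be a countable $G$-finite $\omega$-categorical structure whose theory is simple. Then $M$ has the small index property, every homomorphism from $\Aut(M)$ to a separable topological group is continuous, and $\Aut(M)$ has uncountable strong cofinality. Moreover, every countable $\omega$-categorical structure whose automorphism group is abstractly isomorphic to $\Aut(M)$ is bi-interpretable with $M$.
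\end{restatable}

We do not settle the question for arbitrary theories.

Our argument has parallels with the proof by Karl and Pinsker~\cite{KarlPinsker} of automatic continuity for projective clone homomorphisms. They call two operations \emph{cognate} if they arise from a common operation by composition with maps which no projective homomorphism can detect. They produce cognacy on finite sets by Ramsey canonisation, and then pass from finite sets to the whole domain. We borrow their term for an analogous relation on sequences of automorphisms. The undetectable maps now come from continuous actions of $\Aut(\BQ,<)$ on $M$, since the conclusions of Corollary~\ref{cor:main} about the group are known for $\Aut(\BQ,<)$. Such actions are again supplied by canonisation, which requires the Ramsey property only of $(\BQ,<)$, and not of $M$.

Our other tools differ from those of~\cite{KarlPinsker}. In place of the finiteness of the number of canonical behaviours we use the independence theorem, and since limits of automorphisms need not be surjective, we use Baire category in place of compactness. The outcome is that six generic sequences tending to the identity are cognate with six sequences whose termwise product is trivial. If five of the generic sequences lie in a subgroup of small index, then eventually so does the sixth.

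Some further ingredients have earlier sources. Choosing generic elements both inside and outside a given subgroup is an idea of~\cite{HHLS,KR}. Solving equations in automorphism groups with the help of an independence relation goes back to~\cite{Lascar92,TentZiegler}, and our actions of $\Aut(\BQ,<)$ are versions of Ehrenfeucht--Mostowski models~\cite{EM}.

\subsection{Organisation of the paper}

Section~\ref{sec:prelim} fixes notation and collects the results we quote, except for those on forking, which are in Section~\ref{sec:independence}. Section~\ref{sec:cognacy} defines cognacy of sequences. Section~\ref{sec:ramsey} constructs actions of $\Aut(\BQ,<)$, and Section~\ref{sec:generic} uses them to treat generic sequences. Theorem~\ref{thm:main} and Corollary~\ref{cor:main} are deduced in Section~\ref{sec:continuity}.

\section{Preliminaries}\label{sec:prelim}

Languages are countable. Throughout, $M$ is a countable a-saturated structure with simple theory $T$, and $G=\Aut(M)=\Aut(\Meq)$. Our references are~\cite{Wagner} for simple theories and~\cite{Kechris} for Baire category.

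\emph{Closed sets.}
We work in a monster model $\FC$ of $\Teq$ containing $\Meq$. In the notation $A\equiv_B A'$ for equality of types, sets carry enumerations, and the image of a set under a map carries the induced enumeration. As $M$ is $\omega$-saturated, $T$ is small, and every countable $\omega$-saturated model of $\Teq$ is isomorphic to $\Meq$.

A subset of $\Meq$ is called \emph{closed} if it is the algebraic closure of a finite subset of $\Meq$. We write $G_A$ for the pointwise stabiliser of $A$. We fix an enumeration of $M$ and let $M_n$ be the closed set generated by its first $n$ elements. Thus every closed set is contained in some $M_n$.

\begin{lemma}\label{lem:homogeneous}
If $A$ is closed and $C\subseteq\FC$ is the algebraic closure of a finite set, then $C'\equiv_A C$ for some closed set $C'$. Every elementary map from a finite union of closed sets into $\Meq$ extends to an element of $G$.
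\end{lemma}

\begin{proof}
An elementary map extends to the algebraic closure of its domain. For the first statement, it thus suffices to realise in $\Meq$ the type over $A$ of a finite tuple generating $C$, which is possible by a-saturation. The second statement follows from the first by a back-and-forth argument with closed sets.
\end{proof}

\emph{The strong topology.}
The subgroups $G_A$, for closed $A$, form a countable neighbourhood base of the identity for a group topology on $G$, which we call the \emph{strong topology}. It need not be separable. It is, however, complete: if a sequence and its sequence of inverses both stabilise on every $M_n$, then the sequence converges strongly to an automorphism. Hence the strong closure of a countable subgroup is a Polish group in the strong topology. We call such a group a \emph{Polish subgroup} of $G$.

\emph{The automorphism group of the rationals.}
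Let $Q=\Aut(\BQ,<)$, with the topology of pointwise convergence.

\begin{fct}\label{fct:Q}
The group $Q$ has the following properties.
\begin{enumerate}
\item Every continuous action of $Q$ on a non-empty compact Hausdorff space has a fixed point~\cite{Pestov}.
\item Every subgroup of $Q$ of index less than $2^{\aleph_0}$ is open~\cite{Truss}.
\item Every homomorphism from $Q$ to a separable topological group is continuous~\cite{RS}.
\item $Q$ has uncountable strong cofinality~\cite{DrosteHolland}.
\end{enumerate}
\end{fct}

\emph{Baire category.}
A subset of a Polish space is \emph{nowhere meagre} if its intersection with every non-empty open set is non-meagre. Equivalently, it is dense and is a Baire space in the induced topology.

\begin{fct}\label{fct:Baire}
Let $P$ be a Polish group and let $X,X_0,X_1,\dots$ be non-empty Polish spaces.
\begin{enumerate}
\item Suppose that two players alternately choose the members of a decreasing sequence of non-empty open subsets of $X$. If the second player has a strategy which forces the intersection to be contained in $Z\subseteq X$, then $Z$ is comeagre~\cite[Thm.~8.33]{Kechris}.
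\item If every $S_n\subseteq X_n$ is nowhere meagre, then $\prod_n S_n$ is nowhere meagre in $\prod_n X_n$~\cite{Oxtoby}.
\item Every subgroup of $P$ of index less than $2^{\aleph_0}$ is non-meagre~\cite[Thm.~4.1]{HHLS}.
\item If $W\subseteq P$ is non-meagre, then $W^{-1}W$ is nowhere meagre in some open neighbourhood of the identity. If $Z\subseteq P$ is comeagre in some non-empty open set, then $Z^{-1}Z$ is a neighbourhood of the identity.
\end{enumerate}
\end{fct}

For the first part of (iv), note that $W$ is nowhere meagre in some non-empty open set $O$, and translate by the inverse of an element of $W\cap O$. The second part is Pettis' theorem~\cite[Thm.~9.9]{Kechris}.

\section{Independence over Closed Sets}\label{sec:independence}

We write $A\ind_B C$ for forking independence. The following fact lists everything that we use about simplicity.

\begin{fct}[\cite{KimPillay,Kim,Wagner}]\label{fct:forking}
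On small subsets of $\FC$, forking independence has the following properties.
\begin{enumerate}
\item It is invariant under automorphisms, symmetric, and preserved when either side is replaced by a subset. Moreover, $A\ind_B B$ always holds.
\item \emph{Transitivity.} If $B\subseteq C$, $A\ind_B C$ and $A\ind_C D$, then $A\ind_B D$.
\item \emph{Existence.} For all $A,B,C$ there is $A'\equiv_B A$ with $A'\ind_B C$.
\item \emph{Type-definability.} Among the triples $(A,B,C)$ for which $(A,B)$ has a given complete type, the condition $A\ind_B C$ is type-definable.
\item \emph{Independence theorem.} Let $B\subseteq A_0\cap A_1$ be closed. If $A_0\ind_B A_1$, $C_0\ind_B A_0$, $C_1\ind_B A_1$ and $C_0\equiv_B C_1$, then there is $C^*$ with $C^*\equiv_{A_0}C_0$ and $C^*\equiv_{A_1}C_1$.
\end{enumerate}
\end{fct}

Item~(iv) holds because, by symmetry, the condition says that $C$ satisfies no formula over $A\cup B$ which divides over $B$. Item~(v) is usually stated for tuples with the same Lascar strong type over $B$. In a simple theory this can be tested on finite subtuples, and in a small simple theory Lascar strong types coincide with strong types~\cite{Kim}. Since $B$ is algebraically closed in $\Teq$, our formulation follows.

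We need the following translation into the group $G$.

\begin{lemma}\label{lem:groupindependence}
Let $A,A_0,A_1,B,C$ be closed.
\begin{enumerate}
\item There is $\alpha\in G_B$ with $\alpha A\ind_B C$.
\item Let $B\subseteq A_0\cap A_1$ and $g\in G_B$. If $A_0\ind_B A_1$, $C\ind_B A_0$ and $gC\ind_B A_1$, then $g\in G_{A_1}G_{A_0}G_C$.
\end{enumerate}
\end{lemma}

\begin{proof}
By Lemma~\ref{lem:homogeneous}, the sets provided by existence and by the independence theorem can be found inside $\Meq$, and the resulting equalities of types are witnessed in $G$. This gives~(i). For~(ii), apply the independence theorem with $C_0=C$ and $C_1=gC$. We obtain $\alpha\in G_{A_0}$ and $\beta\in G_{A_1}$ with $\alpha C=C^*$ and $\beta C^*=gC$, as enumerated sets. Hence $(\beta\alpha)^{-1}g\in G_C$.
\end{proof}

\section{Cognacy}\label{sec:cognacy}

In~\cite{KarlPinsker}, cognacy is designed so that the homomorphisms in question take equal values on cognate operations. A homomorphism defined on $G$ may well be injective, so the most we can ask for is that it asymptotically fails to separate two sequences.

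\begin{definition}
A \emph{canonical action} is a homomorphism $\rho\colon Q\to G$ under which every element of $\Meq$ has an open stabiliser in $Q$. Two sequences $(x_n)$ and $(y_n)$ in $G$ are \emph{cognate} if there are a canonical action $\rho$ and a sequence $v_n\to1$ in $Q$ such that $y_n=\rho(v_n)x_n$ for all $n$.
\end{definition}

The name is justified by the following observation. If $a\in M$ is fixed by the stabiliser of a finite tuple $s$ of rationals, then $vs\mapsto\rho(v)a$ is a canonical function in the sense of~\cite{BodirskyPinsker} from the orbit of $s$ to $M$.

\begin{lemma}\label{lem:blind}
Let $(x_n)$ and $(y_n)$ be cognate, and set $k_n=y_nx_n^{-1}$.
\begin{enumerate}
\item Every subgroup of $G$ of index less than $2^{\aleph_0}$ contains $k_n$ for all large $n$.
\item For every homomorphism $\pi$ from $G$ to a separable topological group, $\pi(k_n)\to1$.
\item Every Bergman sequence in $G$ has a member containing all $k_n$.
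\end{enumerate}
\end{lemma}

\begin{proof}
Pull back the subgroup, the homomorphism or the Bergman sequence along the witnessing action $\rho$, and apply Fact~\ref{fct:Q}(ii)--(iv).
\end{proof}

Canonical actions are continuous even for the strong topology.

\begin{lemma}\label{lem:strongcontinuity}
If $\rho$ is a canonical action and $A$ is closed, then $\rho^{-1}(G_A)$ is open in $Q$.
\end{lemma}

\begin{proof}
There is a finite $S\subseteq\BQ$ whose pointwise stabiliser $Q_S$ fixes a finite generating set of $A$. Then $Q_S$ acts continuously on $A$ with finite orbits. Since $Q_S\cong Q^{|S|+1}$, Fact~\ref{fct:Q}(i), applied to each orbit of each factor, shows that this action is trivial.
\end{proof}

\begin{definition}
A \emph{system} is a family $x=(x_{n,i})_{n\in\BN,\,0\leq i\leq5}$ with $x_{n,i}\in G_{M_n}$. It is \emph{solvable} if there are sequences $(y_{n,i})_n$ cognate with $(x_{n,i})_n$, for $0\leq i\leq 5$, such that
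\[
y_{n,5}\,y_{n,4}\,y_{n,3}\,y_{n,2}\,y_{n,1}\,y_{n,0}=1\qquad\text{for all }n\in\BN.
\]
\end{definition}

We will show that generic systems are solvable.

\section{Ramsey: canonical actions can be made independent}\label{sec:ramsey}

A \emph{canonical set} is a countable set $N\subseteq\FC$ together with an action of $Q$ on $N$ by elementary permutations, such that every point has an open stabiliser. An \emph{extension} of $N$ is a canonical set containing $N$ whose action restricts to the given one. The proof of the next lemma is the canonisation argument of~\cite{BodirskyPinsker,KarlPinsker}, with a space of types in place of the space of functions modulo $G$.

\begin{lemma}\label{lem:canonise}
Let $N$ be a canonical set, let $U\leq Q$ be an open subgroup fixing $A\subseteq N$ pointwise, and let $E\subseteq\FC$ be countable. Then some extension of $N$ contains a set $E'\equiv_A E$ such that $E'\ind_A vE'$ for all $v\in Q\setminus U$.
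\end{lemma}

\begin{proof}
Let $X=N\sqcup(Q/U\times E)$, where $Q$ acts on the second part by translating cosets. Then $X$ is countable and all its points have open stabilisers. Give $(s,e)$ the sort of $e$. For a sort-preserving function $\varphi\colon X\to\FC$ and a coset $s=vU$, write
\[
A_s=(\varphi(va))_{a\in A},\qquad E_s=(\varphi(s,e))_{e\in E}.
\]
The first tuple does not depend on the representative $v$. Consider the following conditions.
\begin{enumerate}[label=(\alph*)]
\item The restriction $\varphi|_N$ is elementary.
\item $(A_s,E_s)\equiv(A,E)$ for all $s$.
\item $E_s\ind_{A_s}E_t$ for all $s\neq t$.
\end{enumerate}

\emph{The conditions can be satisfied.} Let $\varphi$ be the identity on $N$, enumerate the cosets, and choose the tuples $E_s$ in this order. As $A_s\equiv A$, there is a tuple $E_s$ satisfying~(b). By existence we may move it over $A_s$ so that $E_s\ind_{A_s}N$, and then over $N$ so that it is independent over $N$ from all earlier tuples. By symmetry, $E_s\ind_N E_t$ holds for all $s\neq t$, and transitivity gives~(c).

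\emph{Canonisation.} By Fact~\ref{fct:forking}(iv), the types of the functions satisfying (a)--(c) form a compact subset of the space of complete types in the variables $X$. This subset is non-empty and $Q$-invariant. The action of $Q$ on it is continuous, because a formula has only finitely many free variables. By Fact~\ref{fct:Q}(i), some $\varphi$ satisfying (a)--(c) has the same type as $\varphi\circ v$ for every $v\in Q$.

By~(a) we may assume that $\varphi$ is the identity on $N$. Setting $v\cdot\varphi(x)=\varphi(vx)$ turns $\varphi(X)$ into an extension of $N$, and $E'=E_U$ is as required.
\end{proof}

\begin{lemma}\label{lem:model}
Every canonical set has an extension which is an elementary submodel of $\FC$ isomorphic to $\Meq$.
\end{lemma}

\begin{proof}
A finite subset of a canonical set is fixed pointwise by an open subgroup. By Lemma~\ref{lem:canonise}, any given $1$-type over it is realised in some extension. As $T$ is small, there are only countably many such types. Hence the union of a suitable countable chain of extensions realises all $1$-types over its finite subsets. It is therefore a countable $\omega$-saturated elementary submodel.
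\end{proof}

For canonical actions $\rho$ and $\rho'$, we say that $\rho'$ \emph{follows $\rho$ inside $A$} if $\rho'(v)a=\rho(v)a$ whenever $v\in Q$ and both $a$ and $\rho(v)a$ lie in $A$.

\begin{prop}\label{prop:free}
Let $\rho$ be a canonical action, let $A\subseteq E$ be closed, and let $F\subseteq Q\setminus\{1\}$ be finite. Then there is a canonical action $\rho'$ which follows $\rho$ inside $A$ and satisfies
\[
E\ind_A\rho'(v)E\quad\text{and}\quad E\ind_A\rho'(v)^{-1}E\qquad\text{for all }v\in F.
\]
\end{prop}

\begin{proof}
Regard $\Meq$ as a canonical set via $\rho$. By Lemma~\ref{lem:strongcontinuity}, there is an open subgroup $U$ which fixes $A$ pointwise and is disjoint from $F$, and hence from $F^{-1}$. Apply Lemma~\ref{lem:canonise} and then Lemma~\ref{lem:model}. This yields an extension $N$ of $\Meq$, a set $E'\subseteq N$ as in Lemma~\ref{lem:canonise}, and an isomorphism $\vartheta\colon N\to\Meq$. By Lemma~\ref{lem:homogeneous}, after composing $\vartheta$ with an element of $G$ we may assume that it maps the enumerated set $E'$ to $E$. In particular, it then fixes $A$ pointwise. Define $\rho'(v)a=\vartheta(v\cdot\vartheta^{-1}(a))$.
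\end{proof}

\section{Generic Systems are Solvable}\label{sec:generic}

We build the six canonical actions by successive approximation. The following definition describes what is remembered about each equation from one step to the next.

\begin{definition}\label{def:partial}
Let $k=(k_0,\dots,k_5)$ and $x=(x_0,\dots,x_5)$ be tuples in $G$, and let $B\subseteq A$ be closed. Set $B_0=B$ and $B_{i+1}=k_ix_iB_i$. We call $(k,x)$ a \emph{partial solution on $B$ within $A$} if
\begin{enumerate}[label=(P\arabic*)]
\item $k_5x_5\cdots k_0x_0\in G_B$;
\item $B_i\subseteq A$ and $x_iB_i\subseteq A$ for all $i\leq5$;
\item $x_iA\ind_{x_iB_i}A$ for all $i\leq5$.
\end{enumerate}
\end{definition}

These conditions are preserved if $x_i$ is replaced by an automorphism with the same restriction to $A$. They are also preserved if $k_i$ is replaced by an automorphism which agrees with it on $A\cap k_i^{-1}A$. If all $k_i$ and $x_i$ lie in $G_A$, then $(k,x)$ is a partial solution on $A$ within $A$.

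The next lemma says that, for sufficiently independent $k_i$, a partial solution can be completed even after the $x_i$ have been prescribed on a larger closed set.

\begin{lemma}\label{lem:complete}
Let $(k,x)$ be a partial solution on $B$ within $A$. Let $A\subseteq D\subseteq E$ be closed sets such that, for all $i\leq5$,
\[
x_iD\subseteq E,\qquad E\ind_A k_iE,\qquad E\ind_A k_i^{-1}E.
\]
Then there are $x_i'\in x_iG_D$ with $k_5x_5'\cdots k_0x_0'=1$.
\end{lemma}

\begin{proof}
\emph{Odd indices.} Fix $i\in\{1,3,5\}$ and set
\[
C=x_iB_i,\qquad L=x_ik_{i-1}E,\qquad R=k_i^{-1}E.
\]
Note that $C\subseteq A\cap x_iA$. Since $x_iA\subseteq E$, we have $x_iA\ind_A R$. Together with~(P3) and transitivity, this gives
\begin{equation}\label{eq:right}
x_iA\ind_C R.
\end{equation}
Since $D\subseteq E$, we also have $k_{i-1}E\ind_A D$, and hence $L\ind_{x_iA}x_iD$. By Lemma~\ref{lem:groupindependence}(i), choose $\alpha\in G_{x_iD}$ with $\alpha L\ind_{x_iD}R$. Then $\alpha L\ind_{x_iA}x_iD$ by invariance, so transitivity gives
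\begin{equation}\label{eq:left}
\alpha L\ind_{x_iA}R.
\end{equation}
By symmetry and transitivity, \eqref{eq:right} and~\eqref{eq:left} imply $\alpha L\ind_C R$.

Set $x_i'=\alpha x_i\in x_iG_D$ and $z_{i-1}=k_ix_i'k_{i-1}x_{i-1}$. Then $z_{i-1}D\subseteq k_i\alpha L$, $D\subseteq k_iR$ and $k_iC=B_{i+1}$. Applying $k_i$ to the last independence, we obtain
\begin{equation}\label{eq:sides}
z_jD\ind_{B_{j+2}}D\quad\text{and}\quad z_jB_j=B_{j+2}\qquad\text{for }j\in\{0,2,4\}.
\end{equation}
Since $x_i'$ agrees with $x_i$ on $B_i$, condition~(P1) shows that $g=z_4z_2z_0$ lies in $G_B$; in particular, $B_6=B$.

\emph{Even indices.} Let $A_0=z_4D$ and $A_1=z_4z_2D$. Both sets contain $B$. Taking $j=4,2,0$ in~\eqref{eq:sides} and applying the identity, $z_4$ and $z_4z_2$, respectively, we get
\[
A_0\ind_B D,\qquad A_1\ind_B A_0,\qquad gD\ind_B A_1.
\]
By Lemma~\ref{lem:groupindependence}(ii), $g\in G_{A_1}G_{A_0}G_D$. Therefore
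\[
1\in G_{A_0}G_{A_1}\,g\,G_D=z_4G_D\,z_2G_D\,z_0G_D.
\]
Choose $\gamma_0,\gamma_2,\gamma_4\in G_D$ with $z_4\gamma_4z_2\gamma_2z_0\gamma_0=1$, and set $x_j'=x_j\gamma_j$ for even $j$.
\end{proof}

Lemma~\ref{lem:complete} does not modify the $k_i$. Hence it can be applied separately to many equations whose coefficients come from the same six canonical actions.

For a Polish subgroup $P$ of $G$, let $\Pi_P=\prod_n(P\cap G_{M_n})^6$ be the Polish space of systems with entries in $P$.

\begin{prop}\label{prop:generic}
Every countable subset of $G$ is contained in a Polish subgroup $P$ such that the solvable systems are comeagre in $\Pi_P$.
\end{prop}

The canonical actions witnessing solvability are not required to take their values in $P$.

\begin{proof}
For $K\in\BN$ and a system $x$, let $[K,x]$ be the set of systems all of whose entries agree on $M_K$ with the corresponding entries of $x$. The entries with $n\geq K$ fix $M_K$ pointwise, so we always take $x_{n,i}=1$ for $n\geq K$ in this notation. We first consider the game in which two players alternately choose such pairs $(K,x)$, with $K$ increasing strictly and $[K,x]$ decreasing. We describe a strategy for the second player which makes every system in the intersection solvable.

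\emph{The invariant.} Fix a decreasing neighbourhood base $(U_n)$ of the identity in $Q$, a countable dense set $Q_0\subseteq Q$, and an enumeration $(u_t,a_t)_{t\in\BN}$ of $Q_0\times\Meq$. Along with her move $[K,x]$, the second player keeps canonical actions $\rho_0,\dots,\rho_5$ and elements $v_n\in U_n\setminus\{1\}$ for $n<K$, such that
\begin{equation}\label{eq:invariant}
\bigl((\rho_i(v_n))_i,(x_{n,i})_i\bigr)\text{ is a partial solution within $M_K$, on some closed set, for each $n<K$.}
\end{equation}
Once chosen, $v_n$ is never changed. Before the first round, $K=0$ and the actions are trivial.

\emph{A round.} Suppose that in round $t$ the first player chooses $[L,y]\subseteq[K,x]$. Put $A=M_K$ and $D=M_L$. For $K\leq n<L$, use Lemma~\ref{lem:strongcontinuity} to choose $v_n\in U_n\setminus\{1\}$ with $\rho_i(v_n)\in G_A$ for all $i$. For these $n$ we also have $y_{n,i}\in G_A$. Thus $((\rho_i(v_n))_i,(y_{n,i})_i)$ is a partial solution within $A$ for every $n<L$.

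Let $E$ be a closed set containing $D$ and all $y_{n,i}D$ with $n<L$. Apply Proposition~\ref{prop:free} to each $\rho_i$, with $F=\{v_n\mid n<L\}$, to obtain $\rho_i'$, and set $k_{n,i}=\rho_i'(v_n)$. As $\rho_i'$ follows $\rho_i$ inside $A$, the pairs $((k_{n,i})_i,(y_{n,i})_i)$ are still partial solutions within $A$. Lemma~\ref{lem:complete} gives $y_{n,i}'\in y_{n,i}G_D$ with
\[
k_{n,5}y_{n,5}'\cdots k_{n,0}y_{n,0}'=1\qquad\text{for all }n<L.
\]

For each $n<L$, choose a closed set $B_{n,0}$ so large that it and all the sets $B_{n,i+1}=k_{n,i}y_{n,i}'B_{n,i}$ contain $D$. Choose $K'>L$ such that $A'=M_{K'}$ contains all the sets $B_{n,i}$ and $y'_{n,i}B_{n,i}$, as well as the points $a_t$ and $\rho_i'(u_t)a_t$. By Lemma~\ref{lem:groupindependence}(i), there are $x_{n,i}'\in G$ which agree with $y_{n,i}'$ on $B_{n,i}$ and satisfy
\[
x_{n,i}'A'\ind_{x_{n,i}'B_{n,i}}A'.
\]
Then $((k_{n,i})_i,(x_{n,i}')_i)$ is a partial solution on $B_{n,0}\supseteq M_L$ within $A'$. For $n\geq L$ set $x_{n,i}'=1$, and for $L\leq n<K'$ choose $v_n\in U_n\setminus\{1\}$ with $\rho_i'(v_n)\in G_{A'}$ for all $i$. The entries of $x'$ agree with those of $y$ on $D$, so $x'$ is a system and $[K',x']\subseteq[L,y]$. The second player plays $[K',x']$ and keeps the actions $\rho_i'$, which restores~\eqref{eq:invariant}.

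\emph{The limit.} Write $\rho_i^t$ and $A^t$ for the actions $\rho_i'$ and the set $A'$ of round $t$. For $s\geq t$, the action $\rho_i^s$ follows $\rho_i^t$ inside $A^t$. In particular, for $u\in Q_0$ and $a\in\Meq$, the sequence $(\rho_i^s(u)a)_s$ is eventually constant.

Now let $v\in Q$ be arbitrary. Choose $t$ with $a\in A^t$, and let $U$ be the stabiliser of $a$ under $\rho_i^t$. It is open and fixes $a$ under all later actions. Picking $u\in Q_0\cap vU$, we see that $\rho_i^s(v)a=\rho_i^s(u)a$ for $s\geq t$. So this sequence is eventually constant too; call its limit $\rho_i^\infty(v)a$. Pointwise limits preserve composition and elementarity, so $\rho_i^\infty$ is an action of $Q$ by automorphisms. It is canonical, since $U$ fixes $a$, and it follows every $\rho_i^t$ inside $A^t$.

Let $z$ belong to all sets played, and fix $n$. In every sufficiently late round, the invariant shows that
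\[
\rho_5^\infty(v_n)z_{n,5}\cdots\rho_0^\infty(v_n)z_{n,0}
\]
fixes the set $M_L$ of that round pointwise. Hence this product is the identity. As $v_n\to1$, the system $z$ is solvable.

\emph{Passing to a Polish subgroup.} Fix the above strategy as a function of the first player's moves. For a countable subgroup of $G$, there are only countably many finite sequences of moves with entries in it. Hence the given countable set lies in a countable subgroup $\Gamma$ such that the strategy answers moves with entries in $\Gamma$ by moves with entries in $\Gamma$. Let $P$ be the strong closure of $\Gamma$.

The sets $[K,x]\cap\Pi_P$, where $x$ has entries in $\Gamma$, are non-empty and open in $\Pi_P$. Every non-empty open subset of $\Pi_P$ contains such a set with $K$ arbitrarily large. After shrinking each move of the first player to a set of this form, the second player can therefore use her strategy in the game of Fact~\ref{fct:Baire}(i) on $\Pi_P$. The proposition follows.
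\end{proof}

\section{Automatic Continuity}\label{sec:continuity}

All three parts of the main theorem rest on the following consequence of Proposition~\ref{prop:generic}.

\begin{lemma}\label{lem:select}
Let $P$ be as in Proposition~\ref{prop:generic}. Let $W,Z_0,Z_1,\ldots\subseteq G$ be such that $W\cap P$ is non-meagre in $P$ and no $Z_n^{-1}Z_n$ contains a neighbourhood of the identity of $P$. Then there is a solvable system $x$ such that, for all large $n$,
\[
x_{n,0}\notin Z_n\qquad\text{and}\qquad x_{n,1},\dots,x_{n,5}\in W^{-1}W.
\]
\end{lemma}

\begin{proof}
By Fact~\ref{fct:Baire}(iv), every $P\setminus Z_n$ is nowhere meagre in $P$, and $W^{-1}W$ is nowhere meagre in $P\cap G_{M_n}$ for all $n$ beyond some $n_0$. By Fact~\ref{fct:Baire}(ii), the systems satisfying the displayed conditions for all $n\geq n_0$ form a nowhere meagre subset of $\Pi_P$. This subset meets the comeagre set of solvable systems.
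\end{proof}

\MainThm*

\begin{proof}
For a solvable system $x$ with witnesses $y_{n,i}$, write $k_{n,i}=y_{n,i}x_{n,i}^{-1}$. Then
\begin{equation}\label{eq:solved}
x_{n,0}^{-1}=k_{n,5}x_{n,5}\cdots k_{n,1}x_{n,1}k_{n,0}.
\end{equation}

(i) Suppose that $H\leq G$ has index less than $2^{\aleph_0}$ and contains no $G_{M_j}$. Pick $g_j\in G_{M_j}\setminus H$, and let $P$ be a Polish subgroup as in Proposition~\ref{prop:generic} containing all $g_j$. Then $H$ contains no neighbourhood of the identity of $P$, while $H\cap P$ is non-meagre in $P$ by Fact~\ref{fct:Baire}(iii). Apply Lemma~\ref{lem:select} with $W=Z_n=H$. By Lemma~\ref{lem:blind}(i), the right-hand side of~\eqref{eq:solved} lies in $H$ for all large $n$, contradicting $x_{n,0}\notin H$.

(ii) Suppose that for each $j$ there is $g_j\in G_{M_j}$ with $\pi(g_j)\notin V$, and choose $P$ containing all $g_j$ as before. Choose symmetric open neighbourhoods $V_0,V_1$ of the identity with $V_0^{32}\subseteq V$ and $V_1^2\subseteq V_0$, and set $W=\pi^{-1}(V_0)$. By separability, countably many left translates of $V_1$ cover the target group. If such a translate contains $\pi(p)$ for some $p\in P$, then it is contained in $\pi(p)V_0$. Hence countably many translates of $W\cap P$ cover $P$, and $W\cap P$ is non-meagre.

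No $g_j$ lies in $W^{32}$, so Lemma~\ref{lem:select} applies with $Z_n=W^{16}$. For large $n$, the six factors $k_{n,i}$ in~\eqref{eq:solved} lie in $W$ by Lemma~\ref{lem:blind}(ii), and the other five lie in $W^2$. Thus $x_{n,0}\in W^{16}$, a contradiction.

(iii) Suppose that $(W_j)$ is a Bergman sequence for which the statement fails. Pick $g_j\in G_{M_j}\setminus W_j$, and choose $P$ containing all $g_j$ as before. Then no $W_n$ contains a neighbourhood of the identity of $P$, and some $W_m\cap P$ is non-meagre in $P$. Apply Lemma~\ref{lem:select} with $W=W_m$ and $Z_n=W_n$. By Lemma~\ref{lem:blind}(iii) and~\eqref{eq:solved}, a single member $W_l$ contains $x_{n,0}$ for all large $n$. This contradicts $x_{n,0}\notin W_n$ once $n\geq l$.
\end{proof}

\begin{Rem}
Simplicity was used only through Fact~\ref{fct:forking}. Theorem~\ref{thm:main} therefore holds for every countable a-saturated structure whose theory carries a relation with the five properties listed there. In particular, neither local character nor base monotonicity is needed.
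\end{Rem}

It remains to specialise to $G$-finite structures.

\MainCor*

\begin{proof}
For finite $A\subseteq M$, the group $\Aut(M/\acleq(A))$ is topologically closed and has finite index in $\Aut(M/A)$, so it is open. The small index property and automatic continuity are thus parts (i) and~(ii) of Theorem~\ref{thm:main}.

By part~(iii), every Bergman sequence has a member containing an open subgroup $U$. By $\omega$-categoricity, $G=UFU$ for some finite set $F$, so a later member equals $G$.

Finally, an abstract isomorphism from $\Aut(M)$ onto the automorphism group of another countable structure is continuous by the above. It is then a homeomorphism by the open mapping theorem for Polish groups. If the other structure is $\omega$-categorical, the two are bi-interpretable by~\cite{AZ}.
\end{proof}

\begin{thebibliography}{99}

\bibitem{AZ} G.~Ahlbrandt and M.~Ziegler, \emph{Quasi finitely axiomatizable totally categorical theories}, Ann. Pure Appl. Logic 30 (1986), 63--82.

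\bibitem{BodirskyPinsker} M.~Bodirsky and M.~Pinsker, \emph{Canonical functions: a proof via topological dynamics}, Contrib. Discrete Math. 16 (2021), no.~2, 36--45.

\bibitem{DNT} J.~D. Dixon, P.~M. Neumann, and S.~Thomas, \emph{Subgroups of small index in infinite symmetric groups}, Bull. London Math. Soc. 18 (1986), 580--586.

\bibitem{DrosteHolland} M.~Droste and W.~C. Holland, \emph{Generating automorphism groups of chains}, Forum Math. 17 (2005), 699--710.

\bibitem{EM} A.~Ehrenfeucht and A.~Mostowski, \emph{Models of axiomatic theories admitting automorphisms}, Fund. Math. 43 (1956), 50--68.

\bibitem{Evans86} D.~M. Evans, \emph{Subgroups of small index in infinite general linear groups}, Bull. London Math. Soc. 18 (1986), 587--590.

\bibitem{EvansHewitt} D.~M. Evans and P.~R. Hewitt, \emph{Counterexamples to a conjecture on relative categoricity}, Ann. Pure Appl. Logic 46 (1990), 201--209.

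\bibitem{EHN} D.~M. Evans, J.~Hubi\v{c}ka, and J.~Ne\v{s}et\v{r}il, \emph{Automorphism groups and Ramsey properties of sparse graphs}, Proc. London Math. Soc. 119 (2019), 515--546.

\bibitem{Herwig} B.~Herwig, \emph{Extending partial isomorphisms for the small index property of many $\omega$-categorical structures}, Israel J. Math. 107 (1998), 93--123.

\bibitem{HHLS} W.~Hodges, I.~Hodkinson, D.~Lascar, and S.~Shelah, \emph{The small index property for $\omega$-stable $\omega$-categorical structures and for the random graph}, J. London Math. Soc. 48 (1993), 204--218.

\bibitem{KarlPinsker} L.~Karl and M.~Pinsker, \emph{Automatic continuity for projective clone homomorphisms}, preprint (2026), arXiv:2611.14490.

\bibitem{Kechris} A.~S. Kechris, \emph{Classical Descriptive Set Theory}, Springer, 1995.

\bibitem{KR} A.~S. Kechris and C.~Rosendal, \emph{Turbulence, amalgamation, and generic automorphisms of homogeneous structures}, Proc. London Math. Soc. 94 (2007), 302--350.

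\bibitem{Kim} B.~Kim, \emph{A note on Lascar strong types in simple theories}, J. Symbolic Logic 63 (1998), 926--936.

\bibitem{KimPillay} B.~Kim and A.~Pillay, \emph{Simple theories}, Ann. Pure Appl. Logic 88 (1997), 149--164.

\bibitem{Lascar91} D.~Lascar, \emph{Autour d'une propri\'et\'e du petit indice}, Proc. London Math. Soc. 62 (1991), 25--53.

\bibitem{Lascar92} D.~Lascar, \emph{Les automorphismes d'un ensemble fortement minimal}, J. Symbolic Logic 57 (1992), 238--251.

\bibitem{LascarShelah} D.~Lascar and S.~Shelah, \emph{Uncountable saturated structures have the small index property}, Bull. London Math. Soc. 25 (1993), 125--131.

\bibitem{Macpherson} D.~Macpherson, \emph{A survey of homogeneous structures}, Discrete Math. 311 (2011), 1599--1634.

\bibitem{MarimonPinsker} P.~Marimon and M.~Pinsker, \emph{A guide to topological reconstruction on endomorphism monoids and polymorphism clones}, preprint (2025), arXiv:2512.01086.

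\bibitem{Oxtoby} J.~C. Oxtoby, \emph{Cartesian products of Baire spaces}, Fund. Math. 49 (1961), 157--166.

\bibitem{Pestov} V.~G. Pestov, \emph{On free actions, minimal flows, and a problem by Ellis}, Trans. Amer. Math. Soc. 350 (1998), 4149--4165.

\bibitem{RS} C.~Rosendal and S.~Solecki, \emph{Automatic continuity of homomorphisms and fixed points on metric compacta}, Israel J. Math. 162 (2007), 349--371.

\bibitem{SinioraSolecki} D.~Siniora and S.~Solecki, \emph{Coherent extension of partial automorphisms, free amalgamation and automorphism groups}, J. Symbolic Logic 85 (2020), 199--223.

\bibitem{TentZiegler} K.~Tent and M.~Ziegler, \emph{On the isometry group of the Urysohn space}, J. London Math. Soc. 87 (2013), 289--303.

\bibitem{Truss} J.~K. Truss, \emph{Infinite permutation groups II. Subgroups of small index}, J. Algebra 120 (1989), 494--515.

\bibitem{Wagner} F.~O. Wagner, \emph{Simple Theories}, Kluwer, 2000.

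\end{thebibliography}

\end{document}
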